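\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \eps {\varepsilon}
\def \bx {\mathbf x}
\def \sgn {\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The optimal exponent in Dvoretzky's theorem for finite sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for large $m$, any $m$ vectors in a Hilbert space can be mapped linearly into any normed space of dimension $m^{C/\sqrt{\eps}}$ so that their lengths are preserved up to a factor of $1+\eps$. The exponent is optimal, apart from the value of the universal constant $C$. In particular, the polynomial dependence on $1/\eps$ that Klartag and Moshe obtained for subspaces fails for finite sets, and Knaster's problem for norms has no polynomial bound even in an approximate form. The upper bound rests on a concentration inequality for sums of bounded random variables, valid in every normed space, in which the probability of an $\eps$-deviation is a power of the dimension that does not depend on $\eps$.
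\end{abstract}

\section{Introduction}

By Dvoretzky's theorem \cite{D}, a finite set of Euclidean vectors can be reproduced almost exactly inside any normed space whose dimension is large enough. How large the dimension has to be, in terms of the number of vectors and the accuracy, is the question behind the Johnson--Lindenstrauss lemma \cite{JL}, with an arbitrary norm in the target.

\medskip We answer this question up to a universal constant in the exponent. The upper bound is as follows.

\begin{theorem} \label{thm_upper}
For any $0<\eps<1/2$ there exists $m_0(\eps)$ with the following property. Let $m \geq m_0(\eps)$, and let $X$ be a normed space with
\begin{equation} \dim X \geq m^{C/\sqrt{\eps}}, \label{eq_dim} \end{equation}
where $C>0$ is a universal constant. Then for any vectors $u_1,\ldots,u_m$ in a Hilbert space $H$ there is a linear map $T: H \to X$ with
\begin{equation} |u_i| \leq \|Tu_i\| \leq (1+\eps)|u_i| \qquad \qquad (i=1,\ldots,m). \label{eq_goal} \end{equation}
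\end{theorem}

For example, by applying the theorem to the pairwise differences, we see that every $m$-point subset of a Hilbert space embeds with distortion $1+\eps$ into every normed space of dimension $m^{2C/\sqrt{\eps}}$, for $m \geq m_0(\eps)$.

\medskip The square root in (\ref{eq_dim}) is the correct order. A norm on $\RR^n$ is called $1$-symmetric if it is invariant under permutations and sign changes of the coordinates.

\begin{theorem} \label{thm_lower}
There are universal constants $c,C>0$ such that the following holds for $0<\eps<c$.
\begin{enumerate}
\item[(i)] If $m \geq \eps^{-C}$, then there are $m$ unit vectors in a Hilbert space and a $1$-symmetric space $X$ with $\dim X \geq m^{c/\sqrt{\eps}}$ for which no linear map satisfies (\ref{eq_goal}).
\item[(ii)] If $m \geq \exp(C\eps^{-1/3})$, then there is an $m$-point subset of a Hilbert space that has no embedding, linear or not, with distortion $1+\eps$ into some $1$-symmetric space of dimension at least $m^{c\eps^{-1/3}}$.
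\end{enumerate}
\end{theorem}

Write $n(m,\eps)$ for the least $n$ such that the conclusion of Theorem \ref{thm_upper} holds whenever $\dim X \geq n$. The two theorems say that for $\eps<c$ and $m \geq m_0(\eps)$,
\begin{equation} \frac{c}{\sqrt{\eps}} \leq \frac{\log n(m,\eps)}{\log m} \leq \frac{C}{\sqrt{\eps}}. \label{eq_sharp} \end{equation}

Milman's proof \cite{Mil71} of Dvoretzky's theorem gives $n(m,\eps) \leq m^{C/\eps^2}$. Schechtman \cite{Sch} brought the Alon--Milman theorem \cite{AM} into the study of the dependence on $\eps$. Paouris and Valettas \cite{PV} then showed that every $n$-dimensional normed space carries a Gaussian vector $G$ with $\EE\|G\|=1$ and
\begin{equation} \PP\left( \big| \|G\| - 1 \big| > \eps \right) \leq C n^{-c\eps} \qquad \qquad (0<\eps<1). \label{eq_PV} \end{equation}
This gives $n(m,\eps) \leq m^{C/\eps}$, which is the best earlier bound known to us. Recently, Klartag and Moshe \cite{KM} proved that if $n \geq (C/\eps)^{(\ell+1)/2}|\log\eps|$, then one can preserve the lengths of all vectors in an $\ell$-dimensional Euclidean space. Their argument uses the rotational symmetry of the sphere, which a finite set lacks. If the Johnson--Lindenstrauss lemma is used first in order to reach a space of small dimension, the resulting exponent is of order $\eps^{-2}|\log\eps|$.

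\medskip It was reasonable to hope for a bound on $n(m,\eps)$ that is polynomial in $m$ and $1/\eps$. When $X=\ell_p^n$, one can take $n=m$ and $\eps=0$, by Carath\'eodory's theorem (compare Ball \cite{Ball}). Moreover, Knaster's conjecture asserted that any continuous function on $S^{m-1}$ is constant on a rotated copy of any given $m$ unit vectors. This would imply $n(m,\eps)\leq m$, and Milman \cite{Mil88} pointed out that it would give polynomial dependence on $1/\eps$ in Dvoretzky's theorem. Kashin and Szarek \cite{KS} disproved Knaster's conjecture. Weaker forms, in which the dimension of the sphere is allowed to be much larger than $m$, are discussed in \cite{BK, DK}. Theorem \ref{thm_lower}(i) with $\eps=m^{-1/C}$ shows that no polynomial version can hold, even for norms and even approximately. For large $m$ there are $m$ unit vectors, and a norm in dimension at least $\exp(m^c)$, which varies by a factor of more than $1+m^{-1/C}$ on every rotated copy of these vectors.

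\medskip The exponent $c\eps$ in (\ref{eq_PV}) is attained by the standard Gaussian vector in $\ell_\infty^n$, see \cite{PV}. We therefore replace Gaussian variables by bounded ones. Our model for the proof of Theorem \ref{thm_upper} is the following:
\begin{center}
{\it Choose a random vector $\theta \in H$ whose marginals in the directions $u_i/|u_i|$ are nearly equal in law and have substantial mass near their maximum. Choose $x_1,\ldots,x_N \in X$ adapted to this law. Set $Tu=\sum_j \langle \theta_j,u\rangle x_j$, where the $\theta_j$ are independent copies of $\theta$.}
\end{center}
When $\theta$ is uniform on a sphere and the $x_j$ are the standard basis of $\ell_\infty^n$, this is the construction of Gordon, Litvak, Pajor and Tomczak-Jaegermann \cite{GLPT}. The next theorem supplies suitable vectors $x_j$ in an arbitrary space.

\begin{theorem} \label{thm_conc}
For any $0<\eps<1/2$ there exists $n_0(\eps)$ with the following property. Let $X$ be a normed space of dimension $n \geq n_0(\eps)$. Let $\xi$ be a symmetric random variable with
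$$ |\xi| \leq 1 \qquad \text{and} \qquad \PP(|\xi|=1) \geq n^{-1/10}. $$
Then there are finitely many vectors $x_j \in X$ such that, for independent copies $\xi_j$ of $\xi$,
$$ \PP\left( \bigg| \Big\| \sum_j \xi_j x_j \Big\| - 1 \bigg| > \eps \right) \leq n^{-1/3}. $$
\end{theorem}

In contrast with (\ref{eq_PV}), the exponents here do not depend on $\eps$. The square root in (\ref{eq_dim}) arises only in the choice of $\theta$. If $\theta$ is taken uniform on a sphere, Theorem \ref{thm_conc} yields $(1+\eps)$-Euclidean subspaces of dimension $c\log n/|\log\eps|$ for $n \geq n_0(\eps)$. In this range it thus recovers the order obtained in \cite{KM}, by a different method; see Remark \ref{rem_sphere}.

\medskip Let us state what is not achieved here. Theorem \ref{thm_upper} requires $m$ to be large in terms of $\eps$, whereas the lower bound holds already for $m \geq \eps^{-C}$. For non-linear embeddings we only locate the exponent between $c\eps^{-1/3}$ and $C\eps^{-1/2}$. Our results do not improve the exponent $(\ell+1)/2$ of \cite{KM} for entire subspaces.

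\medskip We prove Theorem \ref{thm_conc} in Section \ref{sec2}. The random vector $\theta$ is constructed in Section \ref{sec3}, where Theorem \ref{thm_upper} is deduced. Section \ref{sec4} contains the proof of Theorem \ref{thm_lower} and can be read independently.

\medskip All spaces are real. We write $|\cdot|$ for the Euclidean norm, $\#S$ for the cardinality of a set, and $\sgn(t)=1$ for $t\geq 0$, $\sgn(t)=-1$ for $t<0$. Logarithms are natural, and $c,C$ stand for positive universal constants that need not be the same at each occurrence. The letters $\sigma_1,\sigma_2,\ldots$ denote independent, uniformly distributed random signs.

\section{Concentration in an arbitrary norm by merging vectors}
\label{sec2}

In this section we prove Theorem \ref{thm_conc}. It suffices to do so with $28\eps$ in place of $\eps$, for $0<\eps<1/16$. Fix such an $\eps$. We assume throughout that $n$ is large in terms of $\eps$, and $o(1)$ refers to $n\to\infty$. Set
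$$ \eta=n^{-1/10}, \qquad N=\lceil n^{1/5}\rceil, \qquad B=(\log n)^{1/3}. $$
A {\it system} is a sequence $\bx=(x_1,\ldots,x_N)$ of vectors in $X$, some of which may be zero, such that
\begin{equation} \Big\| \sum_{j=1}^N a_jx_j \Big\| \leq B\max_j |a_j| \qquad \qquad (a\in\RR^N). \label{eq_system} \end{equation}
As in \cite{PV, Sch}, the starting point is a form of the Alon--Milman dichotomy. A proof is given in the Appendix.

\begin{lemma} \label{lem_AM}
Either there is a centered Gaussian vector $G$ in $X$ with
$$ \PP\left( \big|\|G\|-1\big|\geq\eps \right)\leq 2n^{-1/2}, $$
or there is a system all of whose vectors have norm at least $1$.
\end{lemma}

The first case will follow from the central limit theorem. In the second case, the norm of $\sum\xi_jx_j$ can be atypically large only because of a few terms that happen to be aligned. We merge such terms into a single vector, so that the rare event becomes typical. This increases a bounded quantity, and hence cannot be repeated many times.

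\medskip We use the parameters
$$ I=\Big\lceil \frac{B}{\eps}\Big\rceil, \quad Q=\Big\lceil \frac{32B^2\log n}{\eps^2}\Big\rceil, \quad r=Q^I, \quad \Lambda=\frac{5B^2r}{\eps^2}, \quad J=\Big\lceil \frac{16B^2\log^2 n}{\eps^2}\Big\rceil. $$
Since $I^2\log\log n=o(\log n)$,
\begin{equation} (2\Lambda J)^{I+1}=n^{o(1)}. \label{eq_small} \end{equation}
In particular $r\leq N$. For $0<p\leq 1$ let $\zeta_j=\delta_j\xi_j$, where $\delta_j\in\{0,1\}$ has mean $p$ and all of the variables $\delta_j,\xi_j$ are independent. For a system $\bx$ define
$$ M_p(\bx)=\EE\Big\|\sum_j\zeta_jx_j\Big\|, \qquad U_p(\bx)=\max_{\#S\leq r}\ \max_{|a_j|\leq 1}\ \EE\Big\|\sum_{j\in S}a_jx_j+\sum_{j\notin S}\zeta_jx_j\Big\|. $$
Thus $U_p$ is the largest mean that can be obtained by prescribing at most $r$ coefficients. By Jensen's inequality, adding an independent symmetric vector cannot decrease the expected norm. Hence for $p\leq p'$,
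\begin{equation} M_p(\bx)\leq M_{p'}(\bx)\leq U_{p'}(\bx)\leq B. \label{eq_mono} \end{equation}

\begin{lemma} \label{lem_tail}
For any system $\bx$ and $0<p\leq 1$,
$$ \PP\Big( \Big\|\sum_j\zeta_jx_j\Big\|>U_p(\bx)+3\eps \Big)\leq \frac1n. $$
\end{lemma}

\begin{proof}
Write $f(a)=\|\sum a_jx_j\|=\max_{y\in Y}\langle y,a\rangle$, where $Y \subseteq \RR^N$ consists of the vectors $(x^*(x_j))_{j\leq N}$ with $\|x^*\|\leq 1$. By (\ref{eq_system}), $\sum|y_j|\leq B$ for $y\in Y$.

Given $y\in Y$, order its coordinates by decreasing absolute value. For some $0\leq i<I$, the coordinates in positions $Q^i+1,\ldots,Q^{i+1}$ have $\ell_1$-norm at most $B/I\leq\eps$. Let $S$ be the set of the first $Q^i$ coordinates in this order, and let $b=(\sgn y_j)_{j\in S}$. Let $y'$ be the vector obtained from $y$ by setting the first $Q^{i+1}$ coordinates to zero. The entries of $y'$ are at most $B/Q^{i+1}$ in absolute value, so
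$$ |y'|^2\leq \frac{B^2}{Q\cdot\#S}. $$
Fix one such choice for each $y$. For each pair $(S,b)$ that occurs, define
$$ g_{S,b}(a)=\sup_y\Big(\sum_{j\in S}|y_j|+\langle y',a\rangle\Big), $$
where the supremum is over all $y\in Y$ with this pair. For $a\in[-1,1]^N$ we have
$$ f(a)\leq\max_{S,b}g_{S,b}(a)+\eps \qquad\text{and}\qquad g_{S,b}(a)\leq f(b,a_{S^c})+\eps, $$
where $(b,a_{S^c})$ agrees with $b$ on $S$ and with $a$ elsewhere. The second inequality shows that $\EE g_{S,b}(\zeta)\leq U_p(\bx)+\eps$.

A convex $\lambda$-Lipschitz function of independent variables with values in $[-1,1]$ exceeds its mean by more than $t$ with probability at most $\exp(-t^2/(8\lambda^2))$, see \cite[Theorem 6.10]{BLM}. The function $g_{S,b}$ is convex, with $\lambda^2\leq B^2/(Q\cdot\#S)$. Therefore
$$ \PP\left(g_{S,b}(\zeta)>U_p(\bx)+2\eps\right)\leq n^{-4\#S}. $$
There are at most $(2n)^k$ pairs with $\#S=k$, and $\sum_{k\geq1}(2n)^kn^{-4k}\leq 1/n$.
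\end{proof}

In order to make an alignment typical we need many disjoint copies of it. If these are not available, we would rather delete the vectors responsible for it. We keep track of both options by allowing deletions at a price $s>0$ per vector. For $w\in[0,1]^N$ write $w\bx=(w_1x_1,\ldots,w_Nx_N)$, which is again a system, and set
$$ M_{p,s}(\bx)=\min_{w}\Big[M_p(w\bx)+s\sum_j(1-w_j)\Big], \qquad U_{p,s}(\bx)=\min_{w}\Big[U_p(w\bx)+s\sum_j(1-w_j)\Big], $$
where the minima are over $w\in[0,1]^N$. Both quantities are at most $B$. The main step of the proof is the following:

\begin{proposition} \label{prop_merge}
Let $n^{-1/100}\leq p\leq 1$ and $0<s\leq n^{-1/6}$. For any system $\bx$ there is a system $\bx'$ with
$$ M_{p,\Lambda s}(\bx')\geq U_{p,s}(\bx)-3\eps. $$
\end{proposition}

\begin{proof}
For $\#S\leq r$ consider the seminorm
$$ F_S(b)=\EE\Big\|\sum_{j\in S}b_jx_j+\sum_{j\notin S}b_j\zeta_jx_j\Big\| \qquad\qquad (b\in\RR^N). $$
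It is the support function of a compact convex set $D_S$, and $\sum|d_j|\leq B$ for $d\in D_S$. For $w\in[0,1]^N$,
$$ U_p(w\bx)\leq\max_S\max_{d\in D_S}\sum_j|d_j|w_j. $$
We apply the minimax theorem to the cube $[0,1]^N$ and the convex hull of all the vectors $(|d_j|)_{j\leq N}$. It yields a random pair $(S,d)$, taking finitely many values, with $d\in D_S$ and
$$ U_{p,s}(\bx)\leq\min_w\sum_j\big[w_j\EE|d_j|+s(1-w_j)\big]=\sum_j\min\{\EE|d_j|,s\}. $$
Put $c_j=|d_j|\min\{1,s/\EE|d_j|\}$, or $c_j=0$ if $\EE|d_j|=0$. Then
\begin{equation} 0\leq c_j\leq|d_j|, \qquad \EE c_j\leq s, \qquad \EE\sum_jc_j\geq U_{p,s}(\bx). \label{eq_c} \end{equation}

Let $K=\lfloor\eps/(sr)\rfloor$. By (\ref{eq_small}) we have $K\geq\eps/(2sr)\geq n^{1/6-o(1)}$, and hence $Be^{-\eta pK}\leq\eps$. Take independent copies $(S^l,d^l,c^l)$ of $(S,d,c)$, for $l=1,\ldots,K$. Set
$$ \Sigma=\bigcup_lS^l, \qquad S^l_*=S^l\setminus\bigcup_{l'\neq l}S^{l'}, \qquad z_l=\sum_{j\in S^l_*}\sgn(d^l_j)x_j. $$
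Let $\bx'$ consist of $z_1,\ldots,z_K$ and the vectors $x_j$ with $j\notin\Sigma$. These are signed sums over disjoint sets of indices, so they satisfy (\ref{eq_system}), and at most $N$ of them are non-zero. Zero vectors have no effect on $M_{p,\Lambda s}$. We may therefore regard $\bx'$ as a system.

Fix the sample, and give weights $v_l\in[0,1]$ to the vectors $z_l$ and $w_j\in[0,1]$ to the vectors $x_j$, $j\notin\Sigma$. For a given $l$, define $b\in\RR^N$ by $b_j=v_l\sgn(d_j^l)$ on $S_*^l$, by $b_j=w_j\sgn(d_j^l)$ outside $\Sigma$, and by $b_j=0$ elsewhere. By the symmetry of the $\zeta_j$,
\begin{equation} \EE\Big\|v_lz_l+\sum_{j\notin\Sigma}w_j\zeta_jx_j\Big\|=F_{S^l}(b)\geq\langle d^l,b\rangle\geq v_l\sum_{j\in S^l_*}c^l_j+\sum_{j\notin\Sigma}w_jc^l_j. \label{eq_oneblock} \end{equation}
Let $\zeta_1',\ldots,\zeta_K'$ be the random coefficients of $z_1,\ldots,z_K$. With probability at least $1-e^{-\eta pK}$, one of them has absolute value $1$. Condition on the absolute values $|\zeta_l'|$, and on this event choose $l$ uniformly among the indices with $|\zeta_l'|=1$. The resulting index is uniform in $\{1,\ldots,K\}$. Discarding the other merged vectors does not increase the expected norm, so (\ref{eq_oneblock}) gives
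$$ \EE\Big\|\sum_lv_l\zeta'_lz_l+\sum_{j\notin\Sigma}w_j\zeta_jx_j\Big\|\geq(1-e^{-\eta pK})\Big(\sum_lv_l\alpha_l+\sum_{j\notin\Sigma}w_j\beta_j\Big), $$
where
$$ \alpha_l=\frac1K\sum_{j\in S^l_*}c^l_j, \qquad \beta_j=\frac1K\sum_lc^l_j. $$
The expression in the last parentheses is at most $B$, so the factor $1-e^{-\eta pK}$ costs at most $\eps$. We now add the price of the deletions, minimize over the weights, and use $\min\{t,\Lambda s\}\geq t-t^2/(\Lambda s)$ for $t\geq0$. This gives
\begin{equation} M_{p,\Lambda s}(\bx')\geq\sum_l\alpha_l+\sum_{j\notin\Sigma}\beta_j-\frac{1}{\Lambda s}\Big(\sum_l\alpha_l^2+\sum_j\beta_j^2\Big)-\eps. \label{eq_new} \end{equation}

It remains to average over the sample. The set $S_*^l\cup\Sigma^c$ is the complement of $\bigcup_{l'\neq l}S^{l'}$. This union has at most $Kr$ elements and is independent of $c^l$. Thus, by (\ref{eq_c}),
$$ \EE\Big[\sum_l\alpha_l+\sum_{j\notin\Sigma}\beta_j\Big]\geq U_{p,s}(\bx)-sKr\geq U_{p,s}(\bx)-\eps. $$
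Moreover $\sum\alpha_l^2\leq B^2/K$, and
$$ \EE\sum_j\beta_j^2\leq\frac1K\EE\sum_jc_j^2+\sum_j(\EE c_j)^2\leq\frac{B^2}{K}+sB. $$
The sum of these two bounds is at most $5B^2rs/\eps=\eps\Lambda s$. Hence the right-hand side of (\ref{eq_new}) has mean at least $U_{p,s}(\bx)-3\eps$, and some sample works.
\end{proof}

Lower deviations are handled by a separate argument.

\begin{lemma} \label{lem_lowertail}
Let $Z_1,\ldots,Z_J$ be independent symmetric random vectors in $X$ such that $\|\sum_l\pm Z_l\|\leq B$ for all choices of signs. Then, with probability at least $1-2/n$,
$$ \Big\|\sum_lZ_l\Big\|\geq\frac1J\sum_l\EE\|Z_l\|-2\eps. $$
\end{lemma}

\begin{proof}
We have $0\leq\|Z_l\|\leq B$. By Hoeffding's inequality, $J^{-1}\sum\|Z_l\|$ falls short of its mean by more than $\eps$ with probability at most $\exp(-2J\eps^2/B^2)\leq1/n$.

The sum $\sum Z_l$ has the same law as $\sum\sigma_lZ_l$. Condition on $Z_1,\ldots,Z_J$, choose functionals $x_l^*$ of norm one with $x_l^*(Z_l)=\|Z_l\|$, and set $a_{lk}=x_l^*(Z_k)$. Testing against the functional $J^{-1}\sum\sigma_lx_l^*$, we obtain
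$$ \Big\|\sum_l\sigma_lZ_l\Big\|\geq\frac1J\sum_l\|Z_l\|+R, \qquad\text{where}\qquad R=\frac1J\sum_{l\neq k}a_{lk}\sigma_l\sigma_k. $$
Since $\sum_k|a_{lk}|\leq B$ for each $l$, we have $\EE R^2\leq2B^2/J$. By Bonami's inequality \cite[Theorem 9.21]{OD}, a polynomial of degree two in random signs satisfies $\|R\|_t\leq(t-1)\|R\|_2$ for $t\geq2$. For $t=\log n$ this gives $\|R\|_t\leq\sqrt2\,\eps/4\leq\eps/e$. Therefore $\PP(|R|>\eps)\leq1/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_conc}]
Suppose that the first alternative of Lemma \ref{lem_AM} holds, and write $G=\sum g_iy_i$ with independent standard Gaussians $g_i$. Repeat each vector $y_i/\sqrt{k\,\EE\xi^2}$ exactly $k$ times. As $k\to\infty$, the corresponding sum with coefficients $\xi_j$ converges in law to $G$. Since $2n^{-1/2}<n^{-1/3}$, a large $k$ works.

We may thus assume that there is a system $\bx^0$ whose vectors have norm at least $1$. Set
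$$ p_t=J^{t-I-1}, \qquad s_t=(2\Lambda)^t/N \qquad\qquad (0\leq t\leq I+1). $$
By (\ref{eq_small}), $n^{-1/100}\leq p_t\leq1$ and $2s_t\leq n^{-1/6}$. We construct systems $\bx^t$ inductively, and write $\mu_t=M_{p_t,s_t}(\bx^t)$. Choosing a random index with $|\zeta_j|=1$, as in the previous proposition, we see that
$$ M_{p_0}(w\bx^0)\geq(1-e^{-\eta p_0N})\cdot\frac1N\sum_jw_j\geq\frac{1}{2N}\sum_jw_j. $$
As $s_0=1/N$, it follows that $\mu_0\geq1/2$. If $t\leq I$ and
\begin{equation} U_{Jp_t,2s_t}(\bx^t)\geq\mu_t+4\eps, \label{eq_go} \end{equation}
then Proposition \ref{prop_merge} provides a system $\bx^{t+1}$ with $\mu_{t+1}\geq\mu_t+\eps$. Since $\mu_t\leq B$, inequality (\ref{eq_go}) must fail for some $t\leq I$. Fix the first such $t$, and put $p=p_t$.

Let $w$ attain the minimum in the definition of $U_{Jp,2s_t}(\bx^t)$. Set $\bx=w\bx^t$ and $\pi=s_t\sum(1-w_j)$. Then
$$ U_{Jp}(\bx)+2\pi<\mu_t+4\eps\leq M_p(\bx)+\pi+4\eps. $$
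In view of (\ref{eq_mono}), this implies $\pi\leq4\eps$. Consequently $M:=M_p(\bx)$ satisfies
\begin{equation} M\geq\mu_t-4\eps\geq\frac14 \qquad\text{and}\qquad U_{Jp}(\bx)\leq M+4\eps. \label{eq_stop} \end{equation}

Give each index $j$ an independent random label in $\{0,1,\ldots,J\}$, where each non-zero label has probability $p$. Let $Z_l$ be the sum of $\xi_jx_j$ over the indices with label $l$, and let $Z=Z_1+\ldots+Z_J$. By Lemma \ref{lem_tail}, applied with $Jp$ in place of $p$, and by (\ref{eq_stop}), we have $\PP(\|Z\|>M+7\eps)\leq1/n$. Hence, with probability at least $1-n^{-1/2}$ over the labels,
\begin{equation} \PP\left(\|Z\|>M+7\eps \,\mid\, \text{labels}\right)\leq n^{-1/2}. \label{eq_lab1} \end{equation}
The random variable $J^{-1}\sum_{l=1}^J\EE(\|Z_l\| \mid \text{labels})$ takes values in $[0,B]$ and has mean $M$. It is therefore at least $M-\eps$ with probability at least $\eps/B>n^{-1/2}$. Fix labels for which both this event and (\ref{eq_lab1}) hold. The vectors $Z_1,\ldots,Z_J$ are now independent, and Lemma \ref{lem_lowertail} shows that
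$$ M-3\eps\leq\|Z\|\leq M+7\eps $$
with probability at least $1-n^{-1/2}-2/n\geq1-n^{-1/3}$. Since $M\geq1/4$, the vectors $x_j/M$ with non-zero labels satisfy the conclusion of the theorem with error $28\eps$.
\end{proof}

\section{A random vector with a sharp edge in prescribed directions}
\label{sec3}

We first describe the random vectors $\theta$ to which Theorem \ref{thm_conc} can be applied. Let $u_1,\ldots,u_m$ be unit vectors in a finite-dimensional Euclidean space $H$. Let $\lambda\geq1$ and $0<\eta\leq1$. We say that a symmetric random vector $\theta\in H$ is {\it $(\lambda,\eta)$-adapted} to $u_1,\ldots,u_m$ if
\begin{equation} \PP(|\langle\theta,u_i\rangle|>\lambda t)\leq\PP(|\langle\theta,u_k\rangle|>t) \qquad\qquad (1\leq i,k\leq m,\ t\geq0), \label{eq_ad1} \end{equation}
and there exists $t_0>0$ with
\begin{equation} \PP(|\langle\theta,u_1\rangle|>\lambda t_0)=0 \qquad\text{and}\qquad \PP(|\langle\theta,u_1\rangle|\geq t_0)\geq\eta. \label{eq_ad2} \end{equation}

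\begin{lemma} \label{lem_transfer}
Let $0<\eps<1/2$, and suppose that $\theta$ is $(1+\eps,\eta)$-adapted to $u_1,\ldots,u_m$. Let $X$ be a normed space of dimension $n\geq\max\{n_0(\eps),\eta^{-10},(4m)^3\}$. Then there is a linear map $T:H\to X$ with $\big|\|Tu_i\|-1\big|\leq7\eps$ for all $i$.
\end{lemma}

\begin{proof}
Set $\lambda=1+\eps$ and normalize so that $t_0=1$. Let $Q_i$ be the quantile function of $|\langle\theta,u_i\rangle|$. By (\ref{eq_ad1}) we have $Q_i\leq\lambda Q_k$ for all $i,k$. Let $\omega$ be uniform in $(0,1)$ and let $\sigma$ be an independent random sign. By (\ref{eq_ad2}), the variable $\xi=\sigma\min\{Q_1(\omega),1\}$ satisfies the assumptions of Theorem \ref{thm_conc}. Let $x_j$ be the vectors given by that theorem, and set $Tu=\sum_j\langle\theta_j,u\rangle x_j$.

Fix $i$. The variable $\langle\theta,u_i\rangle$ has the law of $\sigma Q_i(\omega)=\rho(\omega)\xi$, where $\lambda^{-1}\leq\rho\leq\lambda^2$, so that $|\rho-1|\leq3\eps$. Hence $Tu_i$ has the law of
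$$ \sum_j\xi_jx_j+\sum_j(\rho(\omega_j)-1)\xi_jx_j. $$
Kahane's contraction principle \cite[Theorem 4.4]{LT} states that
$$ \PP\Big(\Big\|\sum a_j\sigma_jy_j\Big\|>t\Big)\leq2\,\PP\Big(\Big\|\sum\sigma_jy_j\Big\|>t\Big) $$
for any vectors $y_j$, any scalars $|a_j|\leq1$ and any $t>0$. Applying it conditionally on the $\omega_j$, we get
$$ \PP\Big(\Big\|\sum_j(\rho(\omega_j)-1)\xi_jx_j\Big\|>6\eps\Big)\leq2\,\PP\Big(\Big\|\sum_j\xi_jx_j\Big\|>2\Big)\leq2n^{-1/3}. $$
Thus $\big|\|Tu_i\|-1\big|>7\eps$ with probability at most $3n^{-1/3}<1/m$, and the union bound completes the proof.
\end{proof}

\begin{remark} \label{rem_sphere}
A uniform random point of $S^{\ell-1}$ is $(1+\eps,(c\eps)^{\ell/2})$-adapted to any collection of unit vectors in $\RR^\ell$. Apply Lemma \ref{lem_transfer} to an $\eps$-net of $S^{\ell-1}$ with at most $(3/\eps)^\ell$ points. It follows that for $n\geq n_0(\eps)$, every $n$-dimensional normed space has a $(1+C\eps)$-Euclidean subspace of dimension at least $c\log n/|\log\eps|$.
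\end{remark}

For a general set of unit vectors we glue together pieces of $A$ different Gaussian measures. On a logarithmic scale, each Gaussian tail is a straight line. We choose these lines to be tangent to a parabola, whose vertex gives the sharp edge. Neighboring tangents stay within distance of order $1/A^2$ of the parabola, and this is the source of the square root in Theorem \ref{thm_upper}.

\begin{proposition} \label{prop_theta}
Let $A\geq2$ be an integer and let $m\geq m_1(A)$. For any unit vectors $u_1,\ldots,u_m\in H$ there is a random vector that is $(1+5/A^2,\,m^{-3A})$-adapted to them.
\end{proposition}

\begin{proof}
In this proof $A$ is fixed, and $o(1)$ tends to zero as $m\to\infty$, uniformly in all of the other variables. Set $\lambda=1+5/A^2$ and
$$ Y_i(\theta)=\frac{\langle\theta,u_i\rangle^2}{2}, \qquad Y=\max_iY_i. $$
Consider the following parabola and its tangent lines:
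$$ s(\tau)=5-\frac{\tau^2}{A^2}, \qquad s_l(\tau)=s(\tau)+\frac{(\tau-l)^2}{A^2} \qquad\qquad (l=1,\ldots,A). $$
Each $s_l$ is a decreasing affine function, and $1\leq s(\tau)\leq s_l(\tau)\leq7$ for $-1\leq\tau\leq A+2$. Put
$$ \beta_l=\frac{A^2\log m}{2l}, \qquad \tau_l=\frac{5A^2+l^2}{2l}, $$
so that $\beta_ls_l(\tau)=(\tau_l-\tau)\log m$. Let $\gamma_l$ be the centered Gaussian measure on $H$ with covariance $\beta_l^{-1}\mathrm{Id}$, multiplied by $m^{\tau_l}$. Note that $\tau_A=3A$. The function $\Gamma_l(s)=\gamma_l(Y_i>s)$ does not depend on $i$, and the usual estimate for the Gaussian tail gives
\begin{equation} \Gamma_l(s_l(\tau))=m^{\tau+o(1)} \qquad\qquad (-1\leq\tau\leq A+2). \label{eq_gauss} \end{equation}
For $l<A$ let $\nu_l$ be the restriction of $\gamma_l$ to the set $\{s_l(l+1)<Y\leq s_l(l-2)\}$. Let $\nu_A$ be the restriction of $\gamma_A$ to $\{Y\leq s_A(A-2)\}$. Define
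$$ \nu=\nu_1+\ldots+\nu_A, \qquad G_i(s)=\nu(Y_i>s). $$
The measure $\nu$ is symmetric, and we let $\theta$ have law $\nu/\nu(H)$. By (\ref{eq_gauss}) and the union bound,
\begin{equation} \nu_l(H)\leq m^{l+2+o(1)}\quad(l<A), \qquad\qquad \gamma_l(Y>s_l(l-2))\leq m^{l-1+o(1)}\quad(l\leq A). \label{eq_mass} \end{equation}

We claim that for all $i$,
\begin{align}
G_i(s(\tau))&\geq m^{\tau-o(1)} && (1\leq\tau\leq A+2), \label{eq_Glow} \\
G_i(s(\tau)+4/A^2)&\leq m^{\tau+o(1)} && (0\leq\tau\leq A+2). \label{eq_Gup}
\end{align}
For (\ref{eq_Glow}), take $l=\min\{\lfloor\tau\rfloor,A\}$. If $l<A$, then $Y_i>s_l(\tau)$ implies $Y>s_l(l+1)$. So in all cases
$$ G_i(s(\tau))\geq\nu_l(Y_i>s_l(\tau))\geq\Gamma_l(s_l(\tau))-\gamma_l(Y>s_l(l-2))=m^{\tau+o(1)}. $$
For (\ref{eq_Gup}), consider the contribution of each $\nu_l$. If $\tau\leq l-2$, then $s(\tau)+4/A^2\geq s_l(l-2)$ and the contribution is zero. If $|\tau-l|\leq2$, then $s(\tau)+4/A^2\geq s_l(\tau)$ and we use (\ref{eq_gauss}). If $\tau>l+2$, then $l<A$ and we use the first bound in (\ref{eq_mass}). This proves the claim.

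The measure $\nu$ is supported in $\{Y\leq5+4/A^2\}\subseteq\{Y\leq\lambda s(1)\}$. Its total mass is at most $2m^{3A}$, while $G_1(s(1))\geq2$. Hence (\ref{eq_ad2}) holds with $t_0=\sqrt{2s(1)}$ and $\eta=m^{-3A}$. In order to prove (\ref{eq_ad1}) it is enough to show that
\begin{equation} G_i(\lambda s)\leq G_k(s) \qquad\qquad (1\leq i,k\leq m,\ s>0). \label{eq_compare} \end{equation}
For $s\geq s(1)$ the left-hand side vanishes. Three ranges remain.

\smallskip
{\it The range $s(A+2)\leq s\leq s(1)$.} Write $s=s(\tau)$ with $1\leq\tau\leq A+2$, and set $\tau'=\sqrt{\tau^2-1}$. Then $\tau'\leq\tau-1/(2A+4)$ and
$$ \lambda s\geq s+5/A^2=s(\tau')+4/A^2. $$
Thus (\ref{eq_compare}) follows from (\ref{eq_Glow}) and (\ref{eq_Gup}).

\smallskip
{\it The range $(\log m)^{-2}\leq s\leq s(A+2)$.} By (\ref{eq_mass}), we have $|G_i-\Gamma_A|\leq m^{A+1+o(1)}$ on $[0,\infty)$ for all $i$. By (\ref{eq_gauss}), $\Gamma_A(s)\geq m^{A+2-o(1)}$. The density of $Y_i$ under $\gamma_A$ is proportional to $e^{-\beta_As}/\sqrt{s}$, so $\Gamma_A(\lambda s)\leq e^{-\beta_A(\lambda-1)s}\Gamma_A(s)$. It follows that
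$$ \Gamma_A(s)-\Gamma_A(\lambda s)\geq m^{A+2-o(1)}, $$
which implies (\ref{eq_compare}).

\smallskip
{\it The range $0<s\leq(\log m)^{-2}$.} Let $|t|\leq3/\log m$. Under $\gamma_l$, the density of $\langle\theta,u_i\rangle$ at $t$ equals $(1+o(1))m^{\tau_l}\sqrt{\beta_l/(2\pi)}$. Conditionally on $\langle\theta,u_i\rangle=t$, every $\langle\theta,u_k\rangle$ is Gaussian with variance at most $1/\beta_l$ and with mean at most $|t|$ in absolute value. Hence, for $1\leq s'\leq7$, the conditional probability that $Y>s'$ is at most
$$ 2m\exp\left(-\beta_l(\sqrt{2s'}-|t|)^2/2\right)=m^{1+o(1)}e^{-\beta_ls'}. $$
So the measures $\nu_1,\ldots,\nu_{A-1}$ and $\gamma_A-\nu_A$ contribute at most $m^{A+1+o(1)}$ to the density of $\langle\theta,u_i\rangle$ at $t$. Under $\nu$, this density is therefore $(1+o(1))m^{3A}\sqrt{\beta_A/(2\pi)}$. Consequently
$$ \frac{\nu(Y_i\leq\lambda s)}{\nu(Y_k\leq s)}=(1+o(1))\sqrt{\lambda}>1, $$
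which is (\ref{eq_compare}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_upper}]
We may assume that the $u_i$ are unit vectors spanning $H$, and that $X$ is finite-dimensional. Let $\eps'=\eps/30$ and $A=\lceil\sqrt{5/\eps'}\rceil$. For large $m$, Proposition \ref{prop_theta} provides a $(1+\eps',m^{-3A})$-adapted random vector. If $\dim X\geq m^{30A}$ and $m$ is large enough, then Lemma \ref{lem_transfer} gives a linear map with $\big|\|Tu_i\|-1\big|\leq7\eps'$ for all $i$. The map $T/(1-7\eps')$ satisfies (\ref{eq_goal}).
\end{proof}

\section{A space that is worse than the cube}
\label{sec4}

In this section we prove Theorem \ref{thm_lower}. The space is of Orlicz type; such spaces were used by Kilbane and Ostrovskii \cite{KO} to obstruct isometric embeddings of finite subsets of $\ell_p$ for $p\neq2$. What matters here is that the Orlicz function is strongly log-convex.

\medskip Let $q=10^8$ and $0<\tau\leq1/(8q)$. Let $k$ be an integer such that $\kappa=(\log k)/13$ is at least $3$. Set
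$$ p=\frac{\kappa}{\tau}, \qquad L=\frac pq, \qquad n=\Big\lfloor\frac{e^{L/8}}{2}\Big\rfloor, \qquad h(t)=L\big(e^{q(t-1)}-1\big), \qquad \phi=e^h. $$
Then $L\geq8\kappa$ and
\begin{equation} n\geq e^{L/16}=k^{c/\tau}. \label{eq_n} \end{equation}
The function $\phi$ is increasing and log-convex, with $\phi(1)=1$. We shall use the bounds
\begin{equation} h'\leq3p\ \text{ on } (-\infty,1+1/q], \qquad\qquad h'\geq\frac p3\ \text{ and }\ h''\geq\frac{qp}{3}\ \text{ on } [1-1/q,\infty), \label{eq_h} \end{equation}
as well as
\begin{equation} 2n\,\phi\Big(1-\frac{1}{2q}\Big)\leq e^{L/8}e^{-3L/8}\leq e^{-2\kappa}. \label{eq_irrelevant} \end{equation}
For $z\in\RR^{2n}$ set $\Phi(z)=\sum_j\phi(z_j)$, and for $x\in\RR^n$ set $\hat x=(x,-x)\in\RR^{2n}$. By (\ref{eq_irrelevant}), $\Phi(0)<1$. Let $X$ be $\RR^n$ with the $1$-symmetric norm whose unit ball is
$$ \{x\in\RR^n\,;\,\Phi(\hat x)\leq1\}. $$
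If $\Phi(z)\leq1$, then $z_j\leq1$ for all $j$. In this case (\ref{eq_h}) shows that for $0\leq\delta\leq1/q$,
\begin{equation} \Phi((1+\delta)z)\leq e^{3p\delta}\Phi(z) \qquad\text{and}\qquad \Phi((1-\delta)z)\geq e^{-3p\delta}\Phi(z). \label{eq_scale} \end{equation}
In particular,
\begin{equation} 1-\tau^2\leq\|x\|\leq1 \qquad\Longrightarrow\qquad \Phi(\hat x)\geq e^{-3\kappa\tau}. \label{eq_nearunit} \end{equation}

The Euclidean configuration is a thin circular cone around a unit vector. Let $e_0,\ldots,e_k$ be orthonormal, and set
$$ u_0=e_0, \qquad u_i=(1-\tau)e_0+\sqrt{1-(1-\tau)^2}\,e_i \qquad\qquad (i=1,\ldots,k). $$
These are unit vectors. For distinct $i,l\geq1$ we have $\langle u_i,u_0\rangle=1-\tau$ and $\langle u_i,u_l\rangle=(1-\tau)^2$, and therefore
\begin{equation} |2u_i-u_0|\leq1+2\tau, \qquad |u_i+u_l|\leq2-\frac\tau2, \qquad |u_i+u_l-u_0|=\sqrt{1+2\tau^2}\leq1+\tau^2. \label{eq_euclid} \end{equation}
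The next lemma says that in $X$, these inequalities force the vectors corresponding to $u_1,\ldots,u_k$ to be short on average.

\begin{lemma} \label{lem_cone}
Let $a,t_1,\ldots,t_k\in\RR^{2n}$. Assume that $\Phi\leq1$ at each of the points
$$ a, \qquad t_i, \qquad \frac{2t_i-a}{1+2\tau}, \qquad \frac{t_i+t_l}{2-\tau/2}, \qquad \frac{t_i+t_l-a}{1+\tau^2} \qquad\qquad (i\neq l). $$
Then
$$ \frac1k\sum_{i=1}^k\Phi(t_i)\leq e^{-100\kappa\tau}+6e^{-\kappa/1200}. $$
\end{lemma}

\begin{proof}
Write $t_{ij}$ for the $j$-th coordinate of $t_i$. The left-hand side is the sum of $\phi(t_{ij})/k$ over all pairs $(i,j)$. By (\ref{eq_irrelevant}), the pairs with $t_{ij}<1-1/(2q)$ contribute at most $e^{-2\kappa}$. For the other pairs, $1-1/(2q)\leq t_{ij}\leq1$. Put $\delta=\tau/400$ and divide these pairs into four classes, according to whether $t_{ij}-a_j$ lies in
$$ [4\tau,\infty), \qquad (-\infty,-\delta], \qquad (-\delta,\delta), \qquad\text{or}\qquad [\delta,4\tau). $$
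Denote the contributions of the four classes by $W_1,\ldots,W_4$.

In the first class we have $(2t_{ij}-a_j)/(1+2\tau)\geq t_{ij}+\tau$. Hence $W_1\leq e^{-p\tau/3}=e^{-\kappa/3}$, by (\ref{eq_h}). In the second class $a_j\geq t_{ij}+\delta$, and so $W_2\leq e^{-p\delta/3}=e^{-\kappa/1200}$.

Now fix one of the last two classes, and let $I_j$ be the set of all $i$ such that $(i,j)$ belongs to it. If $i\in I_j$, then $a_j\geq1-1/q$ and $\phi(t_{ij})\leq e^{12\kappa}\phi(a_j)$. Let $W$ be the contribution of this class. By the Cauchy--Schwarz inequality and $\Phi(a)\leq1$,
\begin{equation} W^2\leq\sum_j\frac{1}{\phi(a_j)}\Big(\frac1k\sum_{i\in I_j}\phi(t_{ij})\Big)^2\leq e^{-\kappa}+\frac{1}{k^2}\sum_j\sum_{\substack{i,l\in I_j\\ i\neq l}}\frac{\phi(t_{ij})\phi(t_{lj})}{\phi(a_j)}, \label{eq_CS} \end{equation}
where the terms with $i=l$ were bounded by $e^{12\kappa}/k=e^{-\kappa}$.

In the third class,
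$$ \frac{t_{ij}+t_{lj}}{2-\tau/2}\geq\frac{t_{ij}+t_{lj}}{2}+\frac\tau8\geq a_j+\frac\tau9. $$
Thus (\ref{eq_h}) gives
$$ \frac{\phi(t_{ij})\phi(t_{lj})}{\phi(a_j)}\leq e^{6p\delta}\phi(a_j)\leq e^{6p\delta-p\tau/27}\phi\Big(\frac{t_{ij}+t_{lj}}{2-\tau/2}\Big). $$
Since $6p\delta-p\tau/27\leq-\kappa/50$, we learn from (\ref{eq_CS}) that $W_3\leq e^{-\kappa/2}+e^{-\kappa/100}$.

In the fourth class we use the lower bound for $h''$:
$$ h(t_{ij}+t_{lj}-a_j)+h(a_j)-h(t_{ij})-h(t_{lj})\geq\frac{qp}{3}\,\delta^2\geq203\,\kappa\tau. $$
By (\ref{eq_scale}), $\Phi(t_i+t_l-a)\leq e^{3\kappa\tau}$. The last term in (\ref{eq_CS}) is therefore at most $e^{-200\kappa\tau}$, and $W_4\leq e^{-\kappa/2}+e^{-100\kappa\tau}$. Adding up the five contributions proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lower}(i)]
Take $\tau=\sqrt\eps$ and $k=\lfloor\sqrt m/2\rfloor$. Consider the vectors
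$$ u_0, \qquad u_i, \qquad 2u_i-u_0, \qquad u_i+u_l, \qquad u_i+u_l-u_0 \qquad\qquad (1\leq i<l\leq k). $$
There are $k^2+k+1\leq m$ of them. Normalizing them, or adding further vectors, does not affect the argument. By (\ref{eq_n}), $\dim X\geq m^{c/\sqrt\eps}$.

Suppose that a linear map satisfies (\ref{eq_goal}) on these vectors. After dividing it by $1+\eps$ we obtain a map $T$ with $(1-\tau^2)|u|\leq\|Tu\|\leq|u|$ on each of them. By (\ref{eq_euclid}), Lemma \ref{lem_cone} applies to $a=\widehat{Tu_0}$ and $t_i=\widehat{Tu_i}$. On the other hand, $\Phi(t_i)\geq e^{-3\kappa\tau}$ by (\ref{eq_nearunit}). Since $3\tau\leq1/2400$, we conclude that
$$ 1\leq e^{-97\kappa\tau}+6e^{-\kappa/2400}\leq1-\tau+6e^{-\kappa/2400}. $$
This is false when $\kappa>2400\log(6/\tau)$, which is the case if $m\geq\eps^{-C}$.
\end{proof}

For non-linear maps, we add long segments to the configuration. They force parallel unit segments to have a common, almost norming functional.

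\begin{proof}[Proof of Theorem \ref{thm_lower}(ii)]
Take $\tau=(20\eps)^{1/3}$, $R=5/\tau$ and $k=\lfloor m/6\rfloor$. The assumption on $m$ ensures that $\kappa\tau\geq1$. Consider the $5k+2\leq m$ points
$$ 0, \qquad u_0, \qquad u_i, \qquad u_0\pm u_i, \qquad \pm Ru_i \qquad\qquad (i=1,\ldots,k). $$
By (\ref{eq_n}), $\dim X\geq m^{c\eps^{-1/3}}$. Suppose that $F$ maps these points into $X$ and satisfies
$$ (1-\eps)|P-P'|\leq\|F(P)-F(P')\|\leq|P-P'|. $$
Define the following vectors, all of norm at most one:
\begin{align*}
x_0&=F(u_0)-F(0), & x_i&=F(u_0)-F(u_0-u_i), \\
x_i'&=F(u_i)-F(0), & x_i''&=F(u_0+u_i)-F(u_0).
\end{align*}
Each of $x_i,x_i',x_i''$ has the form $F(P+u_i)-F(P)$, where $\alpha=\langle P,u_i\rangle$ satisfies $|\alpha|\leq1$ and $|P-\alpha u_i|^2\leq2\tau$. For such a point $P$,
$$ |P+Ru_i|+|Ru_i-(P+u_i)|\leq2R-1+\frac{2\tau}{R-2}\leq2R-1+\frac{\tau^2}{2}. $$
Let $y_i^*$ be a functional of norm one that norms $F(Ru_i)-F(-Ru_i)$. Then
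$$ y_i^*\big(F(P+u_i)-F(P)\big)\geq2R(1-\eps)-\Big(2R-1+\frac{\tau^2}{2}\Big)=1-\tau^2. $$
Hence $z_i=(x_i+x_i'+x_i'')/3$ satisfies $1-\tau^2\leq\|z_i\|\leq1$.

Let $t_i$ and $s_i$ be the coordinatewise minimum and maximum of the three vectors $\hat x_i,\hat x_i',\hat x_i''$. Then $\hat z_i\leq(t_i+2s_i)/3$ coordinatewise, and $\Phi(s_i)\leq3$. By (\ref{eq_nearunit}), the log-convexity of $\phi$ and H\"older's inequality,
$$ e^{-3\kappa\tau}\leq\Phi(\hat z_i)\leq\Phi(t_i)^{1/3}\Phi(s_i)^{2/3}, $$
so that $\Phi(t_i)\geq e^{-9\kappa\tau}/9$. Next, for all $i,l\geq1$,
$$ x_i+x_l'-x_0=F(u_l)-F(u_0-u_i), \qquad x_i+x_l''=F(u_0+u_l)-F(u_0-u_i). $$
These vectors have norms at most $|u_i+u_l-u_0|$ and $|u_i+u_l|$, respectively. Since $\Phi$ is increasing in each coordinate, (\ref{eq_euclid}) shows that Lemma \ref{lem_cone} applies to $a=\hat x_0$ and $t_1,\ldots,t_k$. As $9\tau\leq1/2400$, it gives
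$$ \frac19\leq e^{-91\kappa\tau}+6e^{-\kappa/2400}. $$
This is impossible, because $\kappa\tau\geq1$ and hence $\kappa\geq8q$.
\end{proof}

\appendix \section{Appendix}

Lemma \ref{lem_AM} combines the theorem of Alon and Milman \cite{AM}, in the form due to Talagrand \cite{Tal}, with one step of the blocking argument of James \cite{James}. We include the short proof of the version that we need.

\begin{proof}[Proof of Lemma \ref{lem_AM}]
By the Dvoretzky--Rogers lemma (see e.g. \cite[Chapter 3]{MS}), there are a Euclidean norm $|\cdot|\geq\|\cdot\|$ on $X$ and orthonormal vectors $e_1,\ldots,e_{\lfloor n/2\rfloor}$ with $\|e_j\|\geq1/4$. Let $G=\sum g_je_j$, with independent standard Gaussians $g_j$, and set $M=\EE\|G\|$. If $M\geq\sqrt{\log n}/\eps$, then the Gaussian concentration inequality gives
$$ \PP\left(\big|\|G\|-M\big|\geq\eps M\right)\leq2e^{-\eps^2M^2/2}\leq2n^{-1/2}, $$
and $G/M$ satisfies the first alternative.

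Assume now that $M<\sqrt{\log n}/\eps$. Let $\delta_j,\delta_j'\in\{0,1\}$ be independent, with mean $n^{-1/2}$. The suprema below are over all $x^*\in X^*$ with $\|x^*\|\leq1$. For such a functional, $\sum|x^*(e_j)|\leq\sqrt n$. By symmetrization,
$$ \EE\sup\sum_j\delta_j|x^*(e_j)|\leq1+\EE\sup\sum_j\sigma_j|\delta_j-\delta_j'|\,|x^*(e_j)|. $$
The contraction inequality for Rademacher processes \cite[Section 4.5]{LT} states that $\EE\sup_{y\in Y}\sum\sigma_j\psi_j(y_j)\leq\EE\sup_{y\in Y}\sum\sigma_jy_j$ for any bounded set $Y$ and any $1$-Lipschitz functions $\psi_j$ that vanish at zero. The right-hand side of the last display is thus at most
$$ 1+\EE\Big\|\sum_j\sigma_je_j\Big\|\leq1+2M. $$
With probability tending to one, at least $N^2$ of the $\delta_j$ equal $1$. By Markov's inequality we can therefore select $N^2$ of the vectors $4e_j$ so that all of their linear combinations with coefficients in $[-1,1]$ have norm at most $8(1+2M)$. For large $n$ this is at most $B^2=(\log n)^{2/3}$.

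Split the selected vectors, which have norm at least $1$, into $N$ groups of size $N$. If one of the groups satisfies (\ref{eq_system}), we are done. Otherwise, for each $l$ there is a combination $z_l$ of the vectors in the $l$-th group, with coefficients in $[-1,1]$, such that $\|z_l\|>B$. Then $z_1/B,\ldots,z_N/B$ is a system whose vectors have norm at least $1$.
\end{proof}

\end{document}
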